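\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zi}{\mathbb{Z}[\mathrm{i}]}
\newcommand{\Qi}{\mathbb{Q}(\mathrm{i})}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calX}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\title{Testing Isomorphism of Random Tensors in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two tensors in $\C^n\otimes\C^n\otimes\C^n$ are isomorphic if invertible changes of basis in the three modes carry one to the other. Whether this can be tested efficiently on average has been open, although the answer is known to be yes when the changes of basis are unitary. We give a deterministic polynomial-time algorithm that, with high probability over a random tensor $A$, decides for every tensor $B$ whether the two are isomorphic and finds the isomorphism. The entries of $A$ may follow any centered sub-Gaussian law on the integers, such as random signs, and the answer is exact. The algorithm whitens each tensor by its Kronecker maximum likelihood estimator, producing a core that is unique up to unitary transformations. Whitening makes the entries dependent and removes the spectral information used by the unitary algorithm. We show that covariants of higher degree nevertheless determine the alignment of two cores, and we bound the bit length of the isomorphism so that it can be recovered by rounding. Isomorphism over $\mathbb{R}$, $\Q$ and $\Z$, and orbit closure intersection for the special linear group, are also solved in polynomial time on average.
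\end{abstract}

\section{Introduction}\label{sec1}
Many classification problems ask whether two three-way arrays agree up to changes of basis. Isomorphism of algebras and equivalence of cubic forms reduce to this question \cite{gq}, and in quantum information it is equivalence under stochastic local operations and classical communication (SLOCC) \cite{dvc}. To state it formally, let $G=GL_n(\C)^3$ act on $\C^n\otimes\C^n\otimes\C^n$ by $gA=(g_1\otimes g_2\otimes g_3)A$. Given $A$ and $B$, we wish to decide whether
\begin{align}\label{problem}
B=gA\quad\text{for some }g\in G.
\end{align}
Problem (\ref{problem}) is at least as hard as graph isomorphism \cite{gq}. Graph isomorphism, however, is easy when one graph is random and the other is arbitrary \cite{bes}. It is natural to ask whether the same is true of tensors.

Existing algorithms do not answer this question. Treating (\ref{problem}) as a polynomial system places it in $\mathsf{AM}$ under the generalized Riemann hypothesis \cite{koiran}. Over a field with $q$ elements, average-case algorithms with running time $q^{O(n)}$ are known \cite{lq,gqt}. Over $\Z$, quantum polynomial-time algorithms are known for the formats $2\times2\times2$ and $2\times3\times3$ \cite{gqss,huff}. The closest work is that of Chizewer, Everett, Mithal and Qiao \cite{cemq}, who solve the unitary and orthogonal versions of (\ref{problem}) in polynomial time for random $A$ with sub-Gaussian entries. They match the eigenvectors of the Gram matrices of the flattenings, which is possible only because the group preserves inner products. In their Table 1, the average-case complexity of (\ref{problem}) itself is listed as open.

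In this article we settle that problem. Our starting point is an idea that Sung and Hoff \cite{sh} used to test separability of covariance matrices. Because the Kronecker maximum likelihood estimator (MLE) is equivariant, whitening by it produces a \emph{core} \cite{hmz} in which an unknown Kronecker transformation survives only as a rotation. Moreover, for random data the whitening is close to the identity, so the core can be studied through the data. We apply both observations to a single tensor. The core is also the minimal vector of Kempf and Ness \cite{kn} and the normal form of \cite{vdd}. Allen-Zhu et al.\ \cite{aglow} used it to reduce a two-mode orbit problem to a unitary one, and the MLE for Gaussian tensors is analyzed in \cite{forw,hc}.

Passing to the core leaves three obstacles: 1) all three Gram matrices of a core are the identity, so the method of \cite{cemq} has nothing to work with; 2) the entries of the core are dependent, and for discrete $A$ they have no density; 3) the core can only be approximated, whereas (\ref{problem}) is an exact question. We meet the first with covariant matrices of higher degree. For the second, we show that whitening barely changes certain high-order mixed derivatives of these matrices. This yields a polylogarithmic number of covariant subspaces, and a union bound amplifies them to almost $n^2$ orthonormal covariant matrices. For the third, we prove a rank bound modulo all primes at once, which forces any isomorphism to have polynomial bit length. The outcome is Theorem \ref{thm2}: with probability at least $1-n^{-\log n}$ over $A$, problem (\ref{problem}) is decided in polynomial time for every $B$.

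The rest of the article proceeds as follows. Section \ref{sec2} fixes notation and introduces the core of a tensor. Section \ref{sec3} describes the algorithm, and Section \ref{sec4} gives its average-case guarantees. Section \ref{sec5} illustrates their consequences, and Section \ref{sec6} discusses what remains open. All proofs are in the Appendix.

\section{Preliminaries}\label{sec2}
\subsection{Notation}
We write $\|\cdot\|_2$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\cond(M)=\|M\|_2\|M^{-1}\|_2$. Distances and orthogonality of matrices refer to the Frobenius norm. Inner products are conjugate-linear in the first argument. For a tensor $T$, let $T_{(a)}$ be its $n\times n^2$ flattening along mode $a$, and let $\|T\|_\flat=\max_a\|T_{(a)}\|_2$. For arbitrary matrices $X,Y,Z$, put
\[
N_1^T(Y,Z)=\big((I,Y,Z)T\big)_{(1)}T_{(1)}^*,\qquad
\tau_T(X,Y,Z)=\langle T,(X,Y,Z)T\rangle=\tr\big(XN_1^T(Y,Z)\big),
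\]
and define $N_2^T(X,Z)$ and $N_3^T(X,Y)$ in the same way. Throughout, $n$ is sufficiently large and
\[
\theta=\log^2n,\qquad \kappa=20\theta/\sqrt n,\qquad D=\lceil\log^4n\rceil,\qquad \ell=\lceil2\log_2D\rceil,\qquad d=14\ell .
\]
In particular $d=O(\log\log n)$. Running times count bit operations.

\subsection{The Core of a Tensor}
Sung and Hoff characterize core covariance matrices by their partial traces (\cite{sh}, Proposition 2). We take the three-mode analogue as a definition.

\begin{definition}
A tensor $C$ is a core if $C_{(a)}C_{(a)}^*=I$ for $a=1,2,3$. It is expanding if, whenever at least one of $X,Y,Z$ has trace zero,
\begin{align}\label{expand}
|\tau_C(X,Y,Z)|\le\kappa n^{-1/2}\|X\|_F\|Y\|_F\|Z\|_F .
\end{align}
\end{definition}

A core has $\|C\|_F^2=n$. To measure how far a tensor is from being a multiple of a core, let
\[
\mu_a(T)=T_{(a)}T_{(a)}^*/\|T\|_F^2-I/n,\qquad \|\mu(T)\|^2=\sum_a\|\mu_a(T)\|_F^2 .
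\]
Every $g\in G$ has a polar decomposition $g_a=\lambda_aU_ae^{tX_a/2}$. Here $\lambda_a>0$, $U_a$ is unitary, the $X_a$ are traceless and Hermitian with $\sum_a\|X_a\|_F^2=1$, and $t=t(g)\ge0$. Given a core $C$, define
\[
f(g)=\log\big(\|gC\|_F^2/n\big)-\frac2n\sum_a\log|\det g_a| .
\]
Up to constants, this is the negative log-likelihood of the separable model with the overall scale profiled out.

\begin{lemma}\label{lem:convex}
If $C$ is an expanding core, $g\in G$ and $t=t(g)$, then
\[
\|\mu(gC)\|\ge\frac{\min\{t,1\}}{10n},\qquad
\frac{\min\{t,t^2\}}{20n}\le f(g)\le t\min\{\|\mu(gC)\|,2\}.
\]
\end{lemma}

Thus the cores in the orbit of $C$ are exactly the tensors $UC$ with $U=(U_1,U_2,U_3)$ unitary. This is the counterpart of the Kronecker-invariance in Proposition 1 of \cite{sh}.

\section{A Core-Based Test of Isomorphism}\label{sec3}
The results of this section are deterministic.

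\subsection{Computing the Core}
We use the gradient descent of \cite{bfgoww}. By Lemma \ref{lem:convex}, it converges fast enough to give polynomially many bits.

\begin{prop}\label{prop:scale}
Let $C$ be an expanding core and $B=gC$, where $\cond(g_a)\le2^b$ for each $a$. From $\poly(n,b)$ bits of $B/\|B\|_F$, one can compute in time $\poly(n,b)$ an $h\in G$ with $t(hg)\le2^{-b}$.
\end{prop}

\subsection{Covariant Matrices and Their Refinement}
For $r\in\{3,4\}$, define a matrix $H_r(T)$ by
\begin{align}\label{gadget}
H_r(T)_{i_0i_r}=\sum\prod_{l=1}^rT_{i_{l-1}j_lk_l}\,\overline{T_{i_lj_lk_{l-1}}},\qquad k_0=k_r,
\end{align}
where the sum is over all indices other than $i_0$ and $i_r$. For a word $w\in\{0,1\}^\ell$, let $Q_w(T)$ be the product obtained by substituting $H_3(T)H_4(T)$ for each $0$ and $H_4(T)H_3(T)$ for each $1$. This matrix has degree $d$ and is computable in polynomial time.

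\begin{lemma}\label{lem:network}
For unitary $U$, $Q_w(UT)=U_1Q_w(T)U_1^*$. If the $d$ occurrences of $T$ and $\bar T$ in $Q_w$ are replaced by arbitrary tensors $T^1,\dots,T^d$, the result has operator norm at most $\prod_l\|T^l\|_\flat$.
\end{lemma}

We extract covariant subspaces from covariant matrices by splitting at eigenvalue gaps, as is done for matrix tuples in \cite{aglow}.

\begin{definition}
Let $R_1,\dots,R_q$ be nonzero orthogonal projections summing to $I$. A block family for them is a set $\calX$ of matrices $X_{uv}=R_uX_{uv}R_v$ of unit Frobenius norm, with at most one matrix for each pair $(u,v)$.
\end{definition}

A block family is orthonormal and has at most $q^2$ members.

\begin{lemma}[Refinement]\label{lem:refine}
Let $\|M_s\|_2\le1$ for $s\le m$, let $M_s'=VM_sV^*$ for an unknown unitary $V$, and let $\eta\in(0,1)$. From $\poly(n,b,\log\frac1\eta)$ bits of these matrices, one can compute the following to $b$ bits in time $\poly(n,m,b,\log\frac1\eta)$:
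\begin{itemize}
\item projections $R_u$ and a block family $\calX$ for them, such that each $M_s$ is within $\eta$ of the span of $\calX$;
\item the matrices $VR_uV^*$, and $X'=VXV^*$ for $X\in\calX$.
\end{itemize}
\end{lemma}

\subsection{Aligning Two Cores}
If $W=\lambda(I+y)$ with $\lambda\ne0$ and $\tr y=0$, define the deviation $\dev(W)=\|y\|_F/\sqrt n$. If $\tr W=0$, set $\dev(W)=\infty$. A large block family gives a rough estimate of $V$.

\begin{lemma}\label{lem:seed}
In Lemma \ref{lem:refine}, suppose $|\calX|\ge n^2/(100\theta)$. Then one of the $n^2$ seeds $Y^{ij}=\sum_{X\in\calX}X'e_ie_j^\top X^*$ satisfies $\dev(V^*Y^{ij})\le\theta$ and $\|Y^{ij}\|_F\ge1/n$.
\end{lemma}

Rough estimates are improved by the higher-order power method. Given cores $C$ and $C'$, a \emph{sweep} replaces $X$ by
\[
X^+=C'_{(1)}\big((I,Y,Z)C\big)_{(1)}^*,
\]
rescaled to Frobenius norm $\sqrt n$, and then updates $Y$ and $Z$ in the same way.

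\begin{lemma}\label{lem:power}
Let $C$ be an expanding core and $C'=UC$ with $U$ unitary. Let $X,Y,Z$ have Frobenius norm $\sqrt n$.
\begin{itemize}
\item[(I)] If $\beta=\max\{\dev(U_2^*Y),\dev(U_3^*Z)\}\le\theta$, then $\dev(U_1^*X^+)\le\beta/2$ and $\|X^+\|_F\ge1$. The same holds in the other modes.
\item[(II)] If $|\langle C',(X,Y,Z)C\rangle|\ge n/2$, then $U_1^*X$, $U_2^*Y$ and $U_3^*Z$ have deviation at most $3$.
\item[(III)] If $g\in G$ and $gC=C$, then every $g_a$ is a scalar matrix.
\end{itemize}
\end{lemma}

Combining these pieces gives the following procedure, whose input is $A$, $B$ and a precision $b$.
\begin{itemize}
\item[] \textbf{Step 1)} By Proposition \ref{prop:scale}, find $h$ and $h'$ such that $hA$ and $h'B$, rescaled, approximate cores $C$ and $C'$.
\item[] \textbf{Step 2)} Apply Lemma \ref{lem:refine} to the matrices $Q_w(C)$ and $Q_w(C')$, with $\eta=n^{-d-3}$. Let $P_1,\dots,P_D$ be the first $D$ projections and $P_1',\dots,P_D'$ their counterparts.
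\item[] \textbf{Step 3)} For $a=2,3$, apply Lemma \ref{lem:refine} to the matrices $N_a^C(P_s,I)$ and $N_a^{C'}(P_s',I)$, with $\eta=1/n$, and form the seeds for mode $a$.
\item[] \textbf{Step 4)} From each of the $n^4$ pairs $(Y,Z)$ of normalized seeds, run $n$ sweeps. Abandon a run if a norm falls below $1/(2n)$. Keep one run for which the computed value of $|\langle C',(X,Y,Z)C\rangle|$ exceeds $3n/4$, and continue it for $O(b+\log n)$ sweeps. Call the result $(W_1,W_2,W_3)$.
\item[] \textbf{Step 5)} Return $\hat g_a=(h_a')^{-1}W_ah_a$ for $a=1,2,3$.
\end{itemize}

\section{Average-Case Guarantees}\label{sec4}
\subsection{The Core of a Random Tensor}
Let the entries of $A$ be independent copies of a random variable $\xi$. Its law may depend on $n$, but the constants $K,\rho>0$ below may not. Implied constants in probability bounds, and the meaning of ``large $n$'', depend only on $K$ and $\rho$.
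\begin{itemize}
\item[] \textbf{(A1)} The real and imaginary parts of $\xi$ are independent, $\bbE\xi=0$, $\sigma^2=\bbE|\xi|^2>0$, and $\bbE\exp(|\xi|^2/(K\sigma)^2)\le2$.
\item[] \textbf{(A2)} $\xi\in\Zi$ and $\sigma\le2^n$. There is a nonzero $\delta\in\Zi$ such that, for an independent copy $\xi'$, the ratio $(\xi-\xi')/\delta$ lies in $\Zi$ and, for each prime $\pi$ of $\Zi$, is not divisible by $\pi$ with probability at least $\rho$.
\end{itemize}
Assumption (A1) allows real entries. Assumption (A2) is needed only for exact answers. It holds for every fixed nonconstant law on $\Zi$: take $\delta$ to be the greatest common divisor of the differences of atoms, and note that finitely many atoms already realize it. Rescaling extends this to fixed laws on $\Qi$ with bounded denominators. The algorithm does not use $\sigma$, $K$, $\rho$ or $\delta$.

\begin{definition}
A tensor $T$ is $\vartheta$-regular if, for all matrices $X,Y,Z$ and all modes $a$,
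\begin{gather}
|\tau_T(X,Y,Z)-n^{-2}\tr X\tr Y\tr Z|\le\vartheta n^{-1}\|X\|_F\|Y\|_F\|Z\|_F,\label{R1}\\
\|T_{(a)}T_{(a)}^*-I\|_2\le\vartheta n^{-1/2},\qquad\max_{ijk}|T_{ijk}|\le\vartheta/n.\label{R2}
\end{gather}
It is regular if it is $\theta$-regular.
\end{definition}

For Gaussian entries, bounds of the form (\ref{R1}) are due to Bri\"et and Vidick \cite{bv} and Pisier \cite{pisier}, and our proof follows their reduction to ranks.

\begin{prop}\label{prop:core}
Under (A1), $T=A/(\sigma n)$ is $(\theta/2)$-regular with probability $1-e^{-\Omega(\log^4n)}$. For every regular $T$ there are positive definite $\gamma_1,\gamma_2,\gamma_3$, with eigenvalues in $[1/2,2]$, such that $C=\gamma T$ is an expanding core.
\end{prop}

\subsection{Symmetry Breaking and Recovery of the Isomorphism}
The next two propositions show that Steps 2 and 3 succeed. In both, $C$ is the core from Proposition \ref{prop:core}. Their conclusions are unchanged if $C$ is replaced by $UC$.

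\begin{prop}\label{prop:indep}
Under (A1), with probability $1-e^{-\Omega(\log^4n)}$, every unit vector $(c_w)\in\C^{2^\ell}$ satisfies $\|\sum_wc_wQ_w(C)\|_2\ge n^{-d-2}$.
\end{prop}

\begin{prop}\label{prop:rich}
Under (A1), the following holds with probability $1-e^{-\Omega(\log^4n)}$. Let $a\in\{2,3\}$, let $P_1,\dots,P_D$ be any mutually orthogonal nonzero projections, and let $\calX$ be any block family with $|\calX|\le n^2/(100\theta)$. Then some $N_a^C(P_s,I)$ is at distance more than $1/n$ from the span of $\calX$.
\end{prop}

The second statement is uniform in the $P_s$, so it does not matter that Step 2 chooses them as functions of $A$. Together the propositions give our first main result.

\begin{thm}\label{thm1}
Under (A1), with probability at least $1-\frac12n^{-\log n}$, the tensor $A$ has the following properties.
\begin{itemize}
\item[(I)] If $gA=A$, then every $g_a$ is a scalar matrix.
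\item[(II)] Let $b\ge1$ and $B=gA$, where $\cond(g_a)\le2^b$ for each $a$. From $\poly(n,b)$ bits of $A/\|A\|_F$ and $B/\|B\|_F$, Steps 1--5 compute in time $\poly(n,b)$ matrices $\hat g_a$ with
\[
\min_{\lambda\in\C}\|\lambda\hat g_a-g_a\|_F\le2^{-b}\|g_a\|_F,\qquad a=1,2,3 .
\]
\end{itemize}
\end{thm}

\subsection{Exact Decision}
A unique isomorphism between rational tensors is rational. Elimination theory, however, bounds its bit length only exponentially in $n$, which is too weak for rounding. The following bound closes this gap.

\begin{prop}\label{prop:height}
Under (A1)--(A2), the following holds with probability $1-e^{-\Omega(\log^4n)}$. Let $B$ be any tensor over $\Zi$, and let $L$ bound the bit lengths of the entries of $A$ and $B$. Suppose $gA=\lambda B$, where each $g_a$ is a nonsingular matrix over $\Zi$ whose entries have no common prime factor. Then $\log\|g_a\|_2$ and $\log\cond(g_a)$ are $O(n^2(L+\log n))$, with an absolute constant.
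\end{prop}

\begin{thm}\label{thm2}
There is a deterministic polynomial-time algorithm that, given $n\times n\times n$ tensors $A$ and $B$ over $\Qi$, either returns $g\in GL_n(\Qi)^3$ with $gA=B$ or reports that $A$ and $B$ are not isomorphic. Under (A1)--(A2), with probability at least $1-n^{-\log n}$ over $A$, its answer to (\ref{problem}) is correct for every $B$ simultaneously.
\end{thm}

In particular, $B$ may be chosen after seeing $A$ and may have arbitrarily long entries. An affirmative answer is always correct, since it comes with a verified isomorphism.

\section{Illustration}\label{sec5}
Theorem \ref{thm2} applies to random signs, with $\delta=2$ and $\rho=1/2$. It also applies to entries uniform on $\{-M,\dots,M\}$ for any $1\le M\le2^n$, with $\delta=1$ and $\rho=1/3$. For complex Gaussian entries, $A/\|A\|_F$ is a Haar-random tripartite quantum state. Theorem \ref{thm1} then recovers the local operations that relate this state to any SLOCC-equivalent one, from the two lists of amplitudes.

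Because the isomorphism is unique up to scalars, it also answers several related questions.

\begin{cor}\label{cor1}
Under (A1)--(A2), with probability at least $1-n^{-\log n}$ over $A$, the following are decided in polynomial time for every $B$.
\begin{itemize}
\item[(I)] For rational $A$ and $B$, isomorphism over $\Q$ and over $\mathbb{R}$. Both coincide with isomorphism over $\C$.
\item[(II)] For integer $A$ and $B$, isomorphism under $GL_n(\Z)^3$.
\item[(III)] For $B$ over $\Qi$, whether the closures of the $SL_n(\C)^3$-orbits of $A$ and $B$ intersect.
\end{itemize}
\end{cor}

In the worst case, orbit closure intersection for tensors is at least as hard as graph isomorphism \cite{lw}.

\section{Discussion}\label{sec6}
We have shown that tensor isomorphism in characteristic zero is solvable in polynomial time on average. The core reduces the general linear group to the unitary group, and the randomness that survives whitening is enough to break the unitary symmetry.

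The result has limits. The guarantees are asymptotic, and the proofs require very large $n$. We have not optimized the running time or run experiments. The algorithm does not recognize the exceptional tensors $A$, for which it may miss an isomorphism. The exact statement assumes bounded denominators, whereas the unitary algorithm of \cite{cemq} allows any fixed sub-Gaussian law on $\Qi$. Finally, the core is defined through positivity, so we obtain no algorithm over finite fields.

Tensors of higher order or unequal side lengths, cubic forms, and small random perturbations of arbitrary tensors are natural next cases. We leave them open.

\appendix
\section*{Appendix}
\section{Proofs of the Theoretical Results}

\subsection{Proofs of the Results from Sections \ref{sec2} and \ref{sec3}}

\begin{proof}[Proof of Lemma \ref{lem:convex}]
Let $X=X_1\otimes I\otimes I+I\otimes X_2\otimes I+I\otimes I\otimes X_3$, so that $\|X\|_2\le\sqrt3$. Then $f(g)=\phi(t)$, where $\phi(t)=\log(\langle C,e^{tX}C\rangle/n)$.

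The function $\phi$ is the cumulant generating function of a random variable bounded by $\sqrt3$. Hence $|\phi'|\le2$, $0\le\phi''\le3$ and $|\phi'''|\le4\phi''$. Since $C$ is a core, $\phi(0)=\phi'(0)=0$. By (\ref{expand}), each of the six cross terms in $\|XC\|_F^2$ is at most $\kappa\|X_a\|_F\|X_{a'}\|_F$ in modulus, so
\[
\phi''(0)=\|XC\|_F^2/n\ge(1-2\kappa)/n\ge1/(2n).
\]
Therefore $\phi''(t)\ge e^{-4t}/(2n)$, and $\phi'(t)\ge(1-e^{-4t})/(8n)\ge\min\{t,1\}/(10n)$. Also
\[
\phi'(t)=\sum_a\tr\big(X_a\mu_a(e^{tX/2}C)\big)\le\|\mu(gC)\|,
\]
which gives the first inequality. The others follow by integrating the lower bound on $\phi'$ and from $\phi(t)\le t\phi'(t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scale}]
Start from $h=(I,I,I)$ and repeat $h_a\leftarrow e^{-\mu_a/6}h_a$ for all $a$, where $\mu=\mu(hB)$. This preserves determinants. Along the direction $-\mu/\|\mu\|$, the logarithm of the squared norm has initial derivative $-\|\mu\|$ and second derivative at most $3$. So one step lowers $f=f(hg)$ by at least $\|\mu\|^2/6$.

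By Lemma \ref{lem:convex}, $\|\mu\|^2\ge1/(100n^2)$ if $t\ge1$, and $f\le10n\|\mu\|^2$ if $t\le1$. Each step therefore lowers $f$ by at least $\min\{1/(600n^2),f/(60n)\}$. Initially $f\le2t(g)=O(\sqrt n\,b)$. After $\poly(n,b)$ steps we have $f<4^{-b}/(20n)$, and hence $t(hg)\le2^{-b}$.

After $k$ steps, $\|h_a^{\pm1}\|_2\le e^k$. Thus $\poly(n,b)$ bits suffice to carry out each step up to factors $I+E_a$ with $\|E_a\|_2\le4^{-b}n^{-5}$. Such errors do not affect the argument, because the rounded $h$ is still an element of $G$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:network}]
Each summed index in (\ref{gadget}) occurs once in a factor $T$ and once in a factor $\bar T$, which gives the equivariance. For the norm, order the factors as they are written. Consecutive factors share an index, the first carries $i_0$, and the last carries $i_r$. So every factor has at least one index pointing left and at least one pointing right. Hence $H_r$ is a product of matrices, each a flattening or its transpose tensored with an identity, up to permutations of indices.
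\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:refine}]
Let $\beta_0=\eta/n^2$ and $\epsilon=c\beta_0^3$ for a small absolute constant $c$. Start with the single projection $I$. For a pair $(u,v)$, write $B_s=R_uM_sR_v$. The test matrices are the real and imaginary (Hermitian) parts of $B_sB_{s'}^*$ on the range of $R_u$, and of $B_s^*B_{s'}$ on the range of $R_v$.

If a test matrix has a gap between consecutive eigenvalues that is estimated to be at least $3\epsilon/(2n)$, split its block at that gap. The estimates are accurate to $\epsilon/(2n)$. After fewer than $n$ splits, all gaps are at most $2\epsilon/n$. Each product $B_sB_{s'}^*$ or $B_s^*B_{s'}$ is then within $O(\epsilon)$, in operator norm, of a multiple of $R_u$ or $R_v$ respectively.

For each pair, let $B$ be one of the $B_s$ whose norm $\beta=\|B\|_2$ is at least half the largest. Using estimates again, we either discard the pair, knowing that all $\|B_s\|_2\le\beta_0$, or keep it, knowing that $\beta\ge\beta_0/4$. In the second case set $X_{uv}=B/\|B\|_F$. Since $B^*B=\beta^2R_v+O(\epsilon)$ and $B_sB^*=c_sR_u+O(\epsilon)$, we get $\beta^2B_s=c_sB+O(\epsilon)$. So $B_s$ is within $\beta_0$ of a multiple of $B$ in operator norm. Summing over blocks, the distance from $M_s$ to the span is at most $n^{3/2}\beta_0\le\eta$.

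The run is described by discrete choices: which test matrix is split, after which eigenvalue, and which blocks are kept. Applying the same choices to the $M_s'$ yields the conjugates by $V$. By the Davis--Kahan theorem, each split magnifies errors by at most $\poly(n/\epsilon)$, so the total loss is $(n/\epsilon)^{O(n)}$. Eigenvalues and spectral projections of rational Hermitian matrices are computable in time polynomial in the number of bits required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:seed}]
Let $\nu=|\calX|$. By orthonormality, $\sum_{ij}\|Y^{ij}\|_F^2=\|\sum_XX'\otimes\bar X\|_F^2=\nu$. Also $\tr(V^*Y^{ij})=e_j^\top(\sum_XX^*X)V^*e_i$, and $\sum_XX^*X$ has trace $\nu$. Hence $\sum_{ij}|\tr(V^*Y^{ij})|^2\ge\nu^2/n$. Some seed $Y$ therefore satisfies
\[
|\tr(V^*Y)|^2\ge\frac{\nu}{2n}\|Y\|_F^2+\frac{\nu^2}{2n^3}.
\]
The first term gives $1+\dev(V^*Y)^2=n\|Y\|_F^2/|\tr(V^*Y)|^2\le200\theta\le\theta^2$. The second gives $\|Y\|_F\ge1/n$.
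\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:power}]
We have $X^+=U_1N_1^C(U_2^*Y,U_3^*Z)^*$ and $\langle C',(X,Y,Z)C\rangle=\tau_C(U_1^*X,U_2^*Y,U_3^*Z)$. So we may assume $U=(I,I,I)$.

(I) Write $Y=\lambda_2(I+y)$ and $Z=\lambda_3(I+z)$ with $y,z$ traceless. Then $|\lambda_2|,|\lambda_3|\ge1/(2\theta)$. Since $N_1^C(I,I)=I$, (\ref{expand}) gives $N_1^C(I+y,I+z)=I+E$ with $\|E\|_F/\sqrt n\le\kappa(2\beta+\beta^2)$. Both claims follow, because $\kappa\theta^2\to0$.

(II) Let $\lambda_1,\lambda_2,\lambda_3$ be the traces of $X,Y,Z$ divided by $n$, so that $|\lambda_a|\le1$. Replacing the matrices by their scalar parts one at a time, (\ref{expand}) gives $|\tau_C(X,Y,Z)-n\lambda_1\lambda_2\lambda_3|\le3\kappa n$. Hence every $|\lambda_a|\ge1/3$.

(III) By Lemma \ref{lem:convex}, $t(g)=0$, so we may take the $g_a$ to be unitary. By (II), their deviations are at most $3$. Moreover $N_1^C(g_2,g_3)^*=g_1$, and likewise in the other modes. By (I), the largest deviation is at most half of itself, so it is zero.
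\end{proof}

\subsection{Proof of Proposition \ref{prop:core}}
We use the Hanson--Wright inequality (\cite{rv}, Theorem 1.1), applied to real and imaginary parts. If $z$ is a vector of distinct entries of $A/\sigma$, $M$ is a fixed matrix and $x\ge0$, then
\begin{align}\label{hw}
\bbP\big(|z^*Mz-\tr M|>K'(\sqrt x\|M\|_F+x\|M\|_2)\big)\le4e^{-x},
\end{align}
where $K'$ depends only on $K$.

\begin{proof}[Proof of the first claim]
The bound on the entries follows from the sub-Gaussian tail. The other bound in (\ref{R2}) follows from (\ref{hw}) with $M=uu^*\otimes I\otimes I$ and $x=O(n)$, for $u$ in a net of the sphere.

For (\ref{R1}), let $\Delta(X,Y,Z)=n^2\tau_T(X,Y,Z)-\tr X\tr Y\tr Z$. Let $\mathcal K_r$ be the set of matrices of rank at most $r$ and operator norm at most $1$. It has a $\frac1{12}$-net in operator norm of size $e^{O(nr)}$. The difference between a matrix and its net point is $\frac1{12}$ times a sum of two elements of $\mathcal K_r$. So the supremum of $|\Delta|$ over $\mathcal K_{r_1}\times\mathcal K_{r_2}\times\mathcal K_{r_3}$ is at most twice its maximum over the nets.

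By symmetry, assume $r_1$ is the largest rank. By (\ref{hw}) with $x=O(nr_1)$, with probability $1-e^{-n}$ this supremum is $O(\sqrt{nr_1}\sqrt{r_1r_2r_3}+nr_1)$ for all ranks. If $r_1\le r_2r_3$, this is $O(n\sqrt{r_1r_2r_3})$.

Suppose instead that $r_1>r:=r_2r_3$. The matrix $N_1^T(Y,Z)$ has rank at most $r$. Thus $X$ can be replaced by an element of $\mathcal K_r$ without changing $\tau_T$, and the previous case gives $n^2|\tau_T|\le r^2+O(nr)=O(nr)$. Also $|\tr X\tr Y\tr Z|\le nr$. So the bound $O(n\sqrt{r_1r_2r_3})$ holds in this case too.

Finally, a matrix with singular values $s_1\ge s_2\ge\cdots$ equals $\sum_r(s_r-s_{r+1})V_r$ with $V_r\in\mathcal K_r$, and
\[
\sum_r(s_r-s_{r+1})\sqrt r\le\sum_rs_r/\sqrt r\le\|X\|_F\sqrt{1+\log n}.
\]
Hence $|\Delta|=O(n\log^{3/2}n)\|X\|_F\|Y\|_F\|Z\|_F$, which gives (\ref{R1}) with $\vartheta=\theta/2$.
\end{proof}

Taking matrices of rank one in (\ref{R1}) shows that a regular $T$ satisfies
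\begin{align}\label{inj}
|\langle u\otimes v\otimes w,T\rangle|^2\le2\theta/n\quad\text{for all unit vectors }u,v,w .
\end{align}

We construct the core from the likelihood equations, in a form that also controls its derivatives. For two tensors $T$ and $S$, put $N_1^{T,S}(Y,Z)=((I,Y,Z)T)_{(1)}S_{(1)}^\top$, so that $N_1^{T,\bar T}=N_1^T$, and similarly in the other modes. For a triple $\Theta$ of matrices, $N_a(\Theta)$ is evaluated at the two components other than $\Theta_a$. Let $\psi(N)=nN^{-1}/\tr(N^{-1})$, and consider the iteration
\[
\Theta\mapsto\big(\psi(N_a^{T,S}(\Theta))\big)_{a=1,2,3},\qquad\text{started at }(I,I,I).
\]
Denote its limit, when it exists, by $\Theta(T,S)$, and put $\tilde c(T)=\Theta(T,\bar T)^{1/2}T$. Let $\mathcal D$ be the set of triples, not necessarily Hermitian, with
\[
\tr\Theta_a=n,\qquad\|\Theta_a-I\|_2\le1/10,\qquad\|\Theta_a-I\|_F\le10\theta .
\]

Call positions $p_1,\dots,p_d\in[n]^3$ \emph{separated} if any two agree in at most one coordinate. Given such positions and $\omega_l\in\C$ with $|\omega_l|=1$, define
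\[
T^\zeta=T+\sum_l\zeta_l\omega_le_{p_l},\qquad S^\zeta=\bar T+\sum_l\zeta_l\bar\omega_le_{p_l},
\]
where $e_p$ is a standard basis tensor. Note that $S^\zeta=\overline{T^\zeta}$ for real $\zeta$.

\begin{lemma}\label{lem:fixed}
Let $T$ be regular and the positions separated. On the polydisc $|\zeta_l|\le1/(100d)$, the limit $\Theta(\zeta)=\Theta(T^\zeta,S^\zeta)$ exists, lies in $\mathcal D$ and is holomorphic. There is also a holomorphic $\Theta^0(\zeta)\in\mathcal D$, even in each $\zeta_l$ and with $\Theta^0(0)=(I,I,I)$, such that $\|\Theta_a(\zeta)-\Theta^0_a(\zeta)\|_2=O(\theta^2n^{-1/2})$.
\end{lemma}

\begin{proof}
Write
\[
N_a^{T^\zeta,S^\zeta}(\Theta)=I+G_a+J_a(\Theta)+E_a(\Theta).
\]
Here $G_a=T_{(a)}T_{(a)}^*-I$, the term $J_a$ is quadratic in $\zeta$, and $E_a$ is the remainder. We bound each term on $\mathcal D$, measuring distances between triples by the maximum over modes.

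By (\ref{R2}), $\|G_a\|_2\le\theta n^{-1/2}$ and $\|G_a\|_F\le\theta$. With $p_l=(i_l,j_l,k_l)$,
\[
J_1(\Theta)=\sum_{l,l'}\zeta_l\zeta_{l'}\omega_l\bar\omega_{l'}(\Theta_2)_{j_{l'}j_l}(\Theta_3)_{k_{l'}k_l}\,e_{i_l}e_{i_{l'}}^\top .
\]
So $\|J_a\|_F\le10^{-3}$, and $J_a$ is $10^{-3}$-Lipschitz from the operator norm to the Frobenius norm.

The remainder $E_a$ consists of $N_a^T(\Theta)-N_a^T(I,I)$ and the terms linear in $\zeta$. Differences of elements of $\mathcal D$ are traceless, so by (\ref{R1}) the former is $O(\theta n^{-1/2})$-Lipschitz in Frobenius norm. By (\ref{inj}), the latter have size and Lipschitz constant $O(\sqrt{\theta/n})$. Hence $E_a$ is $O(\theta n^{-1/2})$-Lipschitz and $\|E_a\|_F=O(\theta^2n^{-1/2})$.

On the set $\|N-I\|_2\le1/100$, differentiation shows that $\psi$ is $3$-Lipschitz in both norms, and $\psi(I)=I$. The iteration therefore maps $\mathcal D$ into itself and contracts in Frobenius norm. The iterates are holomorphic in $\zeta$ and converge uniformly, which proves the first claim.

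The same argument applies to the map $\Theta\mapsto(\psi(I+J_a(\Theta)))_a$. Let $\Theta^0(\zeta)$ be its fixed point. If $\Theta$ is diagonal, then separation leaves only the terms $l=l'$ in $J_a(\Theta)$. So all iterates of this map are diagonal and depend only on the $\zeta_l^2$. Finally, subtracting the two fixed point equations gives
\[
\max_a\|\Theta_a-\Theta_a^0\|_2\le3\max_a\|G_a+E_a(\Theta)\|_2+3\cdot10^{-3}\max_a\|\Theta_a-\Theta_a^0\|_2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the second claim]
Take $\zeta=0$ in Lemma \ref{lem:fixed}. The iterates are then positive definite, and $\Theta_a=I+O(\theta^2n^{-1/2})$. The fixed point equation says that the Gram matrix $\Theta_a^{1/2}N_a^T(\Theta)\Theta_a^{1/2}$ of $\tilde c(T)$ is scalar. The three scalars agree, since the three traces do. So $C=\alpha\tilde c(T)$ is a core for some $\alpha=1+O(\theta^2n^{-1/2})$, and we take $\gamma_a=\alpha^{1/3}\Theta_a^{1/2}$.

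Now $\tau_C(X,Y,Z)=\alpha^2\tau_T(\Theta_1^{1/2}X\Theta_1^{1/2},\Theta_2^{1/2}Y\Theta_2^{1/2},\Theta_3^{1/2}Z\Theta_3^{1/2})$. If $\tr X=0$, then $|\tr(\Theta_1X)|\le10\theta\|X\|_F$. The other two traces are at most $1.1\sqrt n\|Y\|_F$ and $1.1\sqrt n\|Z\|_F$. Thus (\ref{R1}) gives (\ref{expand}).
\end{proof}

\subsection{Proof of Proposition \ref{prop:indep}}
We first show that whitening has little effect on mixed derivatives at separated positions.

\begin{lemma}\label{lem:deriv}
Let $T$ be regular and the positions separated. Then, differentiating in real $\zeta$,
\[
\Big\|\partial_{\zeta_1}\cdots\partial_{\zeta_d}\big[Q_w(\tilde c(T^\zeta))-Q_w(T^\zeta)\big]_{\zeta=0}\Big\|_2\le n^{-1/2+o(1)},
\]
uniformly in $T$, $w$, the positions and the $\omega_l$.
\end{lemma}

\begin{proof}
Let $Q_w(T,S)$ denote $Q_w$ with $S$ in place of $\bar T$. Define square roots on $\mathcal D$ by their power series. Then
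\[
F(\zeta)=Q_w\big(\Theta(\zeta)^{1/2}T^\zeta,\ (\Theta(\zeta)^{1/2})^\top S^\zeta\big)
\]
is holomorphic on the polydisc and equals $Q_w(\tilde c(T^\zeta))$ for real $\zeta$. Define $F^0$ in the same way using $\Theta^0$.

All tensors appearing as arguments have $\|\cdot\|_\flat\le2$. By Lemmas \ref{lem:network} and \ref{lem:fixed}, $\|F-F^0\|_2=O(d2^d\theta^2n^{-1/2})$. By Cauchy's estimate, the coefficients of $\zeta_1\cdots\zeta_d$ in $F$ and $F^0$ differ by at most $(100d)^d$ times this bound. That is $n^{-1/2+o(1)}$, because $d=O(\log\log n)$.

Every nonconstant Taylor term of $\Theta^0$ is divisible by some $\zeta_l^2$. So $\zeta_1\cdots\zeta_d$ has the same coefficient in $F^0$ as in $Q_w(T^\zeta,S^\zeta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:indep}]
\emph{The graph of a word.} Let $\Gamma_w$ have one vertex for each of the $d$ factors of $Q_w$, and an edge of color $a$ for each summed index in mode $a$. Its root is the factor carrying the row index. The graph of $H_3$ is $K_{3,3}$ minus an edge, and that of $H_4$ is the cube minus an edge. Both are simple and have no bridge. Hence $\Gamma_w$ is simple and connected, and its bridges are exactly the edges joining consecutive copies of $H_3$ and $H_4$. The rooted graph therefore determines $w$. Since the coloring is proper, $\Gamma_w$ has no nontrivial automorphism preserving the root and the colors.

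\emph{Marked positions.} By the Paley--Zygmund inequality, $\bbP(|\xi-\xi'|\ge\sigma)\ge\rho_0$ for some $\rho_0=\rho_0(K)>0$. Let $m=\lceil(2/\rho_0)^d2^\ell\log^2n\rceil$, which is polylogarithmic in $n$. Fix a unit vector $c$ and a word $w$ with $|c_w|\ge2^{-\ell/2}$.

Take $m$ copies of $\Gamma_w$, and give all their indices, including the free ones, distinct values in $[n]$. Vertex $l$ of copy $\nu$ then specifies a position $p_{l\nu}$, and the free indices of copy $\nu$ specify a matrix entry $(i_\nu,i_\nu')$. Any two of the $md$ positions agree in at most one coordinate.

\emph{Decoupling.} Let $\mathcal E_c$ be the event that $T$ is $(\theta/2)$-regular and $\|\sum_vc_vQ_v(\tilde c(T))\|_2\le n^{-d-1}$. For each $l$, draw an independent copy of the block $(T_{p_{l\nu}})_{\nu\le m}$. Let $\Delta_l=\sum_\nu\delta_{l\nu}e_{p_{l\nu}}$ be the copy minus the original. Applying the Cauchy--Schwarz inequality once for each block, as in \cite{ctv}, gives
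\begin{align}\label{decouple}
\bbP(\mathcal E_c)^{2^d}\le\bbP\Big(T+\sum_{l\in\Lambda}\Delta_l\in\mathcal E_c\text{ for all }\Lambda\subseteq[d]\Big).
\end{align}
Suppose the event on the right occurs. Then $|\delta_{l\nu}|\le\theta/n$. Consider the box of tensors $T+\sum_{l,\nu}x_{l\nu}\delta_{l\nu}e_{p_{l\nu}}$ with $x_{l\nu}\in[0,1]$. Every tensor in the box is regular. Indeed, the entry bound holds by convexity, the Gram matrices change by $n^{-1+o(1)}$, and by (\ref{inj}) the form $\tau$ changes by $n^{-3/2+o(1)}$ on matrices of unit norm.

Let $\nabla$ be the $d$-fold finite difference in the directions $\Delta_1,\dots,\Delta_d$. By telescoping, it is a sum of $m^d$ finite differences along single positions $p_{1\nu_1},\dots,p_{d\nu_d}$. Each of these equals $\prod_l|\delta_{l\nu_l}|$ times an average over the box of a mixed derivative as in Lemma \ref{lem:deriv}. For every word $v$, therefore,
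\begin{align}\label{differror}
\|\nabla(Q_v\circ\tilde c)-\nabla Q_v\|_2\le m^d(\theta/n)^dn^{-1/2+o(1)}=n^{-d-1/2+o(1)} .
\end{align}

\emph{The main term.} Since $Q_v$ is homogeneous of degree $d$, $\nabla Q_v$ is the sum over all bijective ways of placing $\Delta_1,\dots,\Delta_d$ at the vertices of $\Gamma_v$. Consider a nonzero term in its $(i_\nu,i_\nu')$ entry. The root uses a position in copy $\nu$, and by connectivity so does every vertex. The bijection thus maps edges of $\Gamma_v$ to edges of $\Gamma_w$ of the same color, and root to root. The graphs have equally many edges, so it is an isomorphism. Hence $v=w$ and the bijection is the identity.

It follows that this entry of $\sum_vc_v\nabla Q_v$ has modulus $|c_w|\prod_l|\delta_{l\nu}|$. On the other hand, the event in (\ref{decouple}) gives $\|\sum_vc_v\nabla(Q_v\circ\tilde c)\|_2\le2^dn^{-d-1}$. Together with (\ref{differror}), this shows that no $\nu$ can have $|\delta_{l\nu}|\ge1/n$ for all $l$. The $\delta_{l\nu}$ are independent, so the right side of (\ref{decouple}) is at most $(1-\rho_0^d)^m$. Thus $\bbP(\mathcal E_c)\le\exp(-2^\ell\log^2n)$.

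\emph{The union bound.} The unit sphere has an $n^{-d-2}$-net of size $\exp(O(2^\ell d\log n))$, and $\|Q_v(\tilde c(T))\|_2\le2^d$. So, with the stated probability, $\|\sum_vc_vQ_v(\tilde c(T))\|_2\ge n^{-d-1}/2$ for all unit $c$. Passing to $C$ multiplies every $Q_v$ by $\alpha^d=1+o(1)$.
\end{proof}

\subsection{Proofs of Proposition \ref{prop:rich} and Theorem \ref{thm1}}

\begin{proof}[Proof of Proposition \ref{prop:rich}]
By symmetry take $a=2$. We first treat $\gamma$, the $P_s$ and $\calX$ as fixed, where $\gamma$ is any positive definite triple with eigenvalues in $[1/2,2]$. Let $z_j\in\C^n\otimes\C^n$ be the $j$th slice of $T$ along mode $2$, and let $\Omega=\gamma_1\otimes\gamma_3$. Then $N_2^{\gamma T}(P_s,I)=\gamma_2M_s\gamma_2$, where
\[
(M_s)_{jj'}=\langle z_{j'},\Omega(P_s\otimes I)\Omega z_j\rangle .
\]
Split $[n]$ into two nearly equal halves $J$ and $J'$. Define the linear map
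\[
L_{J'}:z\mapsto\big(\langle z_{j'},\Omega(P_s\otimes I)\Omega z\rangle\big)_{s\le D,\ j'\in J'} .
\]
Call $J'$ \emph{good} if $L_{J'}$ has at least $Dn/(20\theta)$ singular values that are at least $1/(32\sqrt n)$. This event depends only on the slices in $J'$.

\emph{If $T$ is regular, one half is good.} Choose a unit vector $v_s$ in the range of $P_s$, and let $u_s=\gamma_1v_s/\|\gamma_1v_s\|$. Let $V_s$ be the matrix with columns $(u_s^*\otimes I)z_j$. By (\ref{R2}) and (\ref{inj}), $\|V_s\|_F^2\ge0.98$ and $\|V_s\|_2^2\le2\theta/n$.

So for one of the halves, say $J'$, the submatrix $V_{s,J'}$ has squared Frobenius norm at least $0.49$ for at least $D/2$ values of $s$. Singular values below $1/(2\sqrt n)$ contribute at most $1/4$ to this. Hence each such submatrix has at least $n/(10\theta)$ singular values that are at least $1/(2\sqrt n)$. For $y=(y_s)_{s\le D}$ with $y_s\in\C^{J'}$, the orthogonality of the $P_s$ gives
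\[
\|L_{J'}^*y\|^2\ge\frac1{16}\sum_s\Big\|(P_s\otimes I)\Omega\sum_{j'}y_{sj'}z_{j'}\Big\|^2\ge\frac1{256}\sum_s\|V_{s,J'}y_s\|^2 .
\]
Thus $J'$ is good.

\emph{Small-ball bound.} Condition on the slices in $J'$, and suppose $J'$ is good. The $J\times J'$ blocks of $M_1,\dots,M_D$ are the image of $z=(z_j)_{j\in J}$ under a direct sum of $|J|$ copies of $L_{J'}$. This map has at least $Dn^2/(50\theta)$ singular values that are at least $1/(32\sqrt n)$.

Let $\mathcal W$ be the space of $J\times J'$ blocks of matrices in $\gamma_2^{-1}(\mathrm{span}\,\calX)\gamma_2^{-1}$. Projecting orthogonally away from $\mathcal W^D$ removes at most $Dn^2/(100\theta)$ of those singular values. So there is an orthogonal projection $\Pi$ of rank $k\ge Dn^2/(100\theta)$, not depending on $z$, such that the blocks are at distance at least $\|\Pi z\|/(32\sqrt n)$ from $\mathcal W^D$.

By (\ref{hw}), $\|\Pi z\|^2\ge k/(2n^2)$ except with probability $e^{-\Omega(k)}=e^{-\Omega(n^2\log^2n)}$. In that case some $\gamma_2M_s\gamma_2$ is at distance at least $c(\theta n)^{-1/2}\ge2/n$ from the span of $\calX$, where $c>0$ is absolute.

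\emph{The union bound.} The $P_s$ are specified by their ranks and a unitary matrix. The family $\calX$ is specified by the ranks of its projections, a unitary matrix, a set of pairs, and the single matrix $\sum X_{uv}$. Hence all admissible $(\gamma,(P_s),\calX)$ have an $n^{-10}$-net, with matching discrete data, of size $e^{O(n^2\log n)}$. For regular $T$, moving to a net point changes each $N_2^{\gamma T}(P_s,I)$ and each $X_{uv}$ by $O(n^{-8})$. The distances therefore change by $o(1/n)$. A union bound over the net and the two halves proves the claim for all $\gamma$, including the one in Proposition \ref{prop:core}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Work on the events of Propositions \ref{prop:core}--\ref{prop:rich}, and write $C_0=\gamma A/(\sigma n)$. Claim (I) follows from Lemma \ref{lem:power}(III).

For (II), apply Proposition \ref{prop:scale} with precision $b'=\poly(n,b)$, to be taken large. It gives $h$ and $h'$ such that $h_a\gamma_a^{-1}$ and $h_a'g_a\gamma_a^{-1}$ are positive multiples of $V_a(I+O(2^{-b'}))$ and $V_a'(I+O(2^{-b'}))$, with $V_a$ and $V_a'$ unitary. Step 1 thus approximates $C=VC_0$ and $C'=UC$, where $U=V'V^*$. Moreover,
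\begin{align}\label{assemble}
g_a\propto(h_a')^{-1}\big(U_a+O(2^{-b'})\big)h_a,\qquad\cond(h_a)=O(1),\qquad\cond(h_a')=O(2^b).
\end{align}

In Step 2, Lemma \ref{lem:network} gives $\|Q_w(C)\|_2\le1$ and $Q_w(C')=U_1Q_w(C)U_1^*$. Suppose the block family had fewer than $2^\ell$ members. Then some unit vector $c$ would satisfy $\|\sum_wc_wQ_w(C)\|_2\le2^{\ell/2}n^{-d-3}$, contradicting Proposition \ref{prop:indep}. So there are at least $2^{\ell/2}\ge D$ projections, and $P_s'=U_1P_sU_1^*$.

In Step 3, $0\preceq N_a^C(P_s,I)\preceq I$ and $N_a^{C'}(P_s',I)=U_aN_a^C(P_s,I)U_a^*$. By Proposition \ref{prop:rich}, both block families have more than $n^2/(100\theta)$ members. By Lemma \ref{lem:seed}, one pair of seeds satisfies the hypothesis of Lemma \ref{lem:power}(I). Each sweep from that pair halves the largest deviation, so that run passes the check in Step 4. By Lemma \ref{lem:power}(II), any run that passes also converges at this rate. Hence $W_a$ agrees with $U_a$, up to a phase, to $O(b+\log n)$ bits with as large a constant as we need. Now (\ref{assemble}) gives the stated accuracy.

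It remains to account for rounding. Lemma \ref{lem:refine} is applied in two stages, each with $\log(1/\eta)=O(d\log n)$. The seeds and sweeps are polynomial maps followed by division by norms of at least $1/(2n)$, so each loses $O(\log n)$ bits. Thus $b'=\poly(n,b)$ suffices.
\end{proof}

\subsection{Proofs of Proposition \ref{prop:height}, Theorem \ref{thm2} and Corollary \ref{cor1}}
Fix an atom $\xi_0$ of $\xi$ with $|\xi_0|\le\sigma$, and let $A'$ be the tensor over $\Zi$ with entries $(A_{ijk}-\xi_0)/\delta$. For $u\in\Zi^n$, write $A'(u)$ for the matrix $\sum_iu_iA'_{i\cdot\cdot}$, and similarly for $A$. A union bound over all primes is not possible. We use instead the linear algebra method of \cite{rbg}, with a pigeonhole count in place of a dimension count, as in Siegel's lemma.

\begin{lemma}\label{lem:rank}
With probability $1-e^{-\Omega(n^2)}$, for every prime $\pi$ and every $u\not\equiv0\pmod\pi$, the matrix $A'(u)$ has rank at least $3n/4$ modulo $\pi$. The same holds in the other two modes.
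\end{lemma}

\begin{proof}
If the claim fails, choose $i_0$ with $u_{i_0}\not\equiv0$ and a largest nonsingular submatrix of $A'(u)$, with rows $J_1$ and columns $J_2$. There are at most $n4^n$ choices of $(i_0,J_1,J_2)$. Fix one.

There are $m\ge n^2/16$ pairs $p=(j,k)$ with $j\notin J_1$ and $k\notin J_2$. Put $x_p=A'_{i_0jk}$. The minor obtained by adjoining row $j$ and column $k$ has the form $x_pF(u)+F_p(u)$, where $F(u)=u_{i_0}\det A'(u)_{J_1J_2}$. The polynomials $F$ and $F_p$ have degree at most $n$ and involve none of the variables $x_{p'}$. Failure implies that
\begin{align}\label{witness}
F(u)\not\equiv0\quad\text{and}\quad x_pF(u)+F_p(u)\equiv0\pmod\pi\quad\text{for all }p .
\end{align}

Generate $x_p$ as $x_p^{\epsilon_p}$, where $x_p^0$ and $x_p^1$ are independent copies and $\epsilon_p$ is a fair bit. Except with probability $e^{-\Omega(n^2)}$, these copies and all entries of $A'$ have modulus at most $M=2^{3n}$. The coefficients of each minor then have total modulus $e^{O(n^2)}$.

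Divide the primes into $e^{O(n)}$ classes: one for each prime with $|\pi|\le2M$, and one containing all the rest. Fix a class, and let $\mathcal I$ be the set of $p$ for which $x_p^0-x_p^1$ is divisible by no prime in the class. For the last class this only requires $x_p^0\ne x_p^1$. By (A2) and Chernoff's bound, $|\mathcal I|\ge\rho m/2$ except with probability $e^{-\rho m/8}$.

Condition on everything but the bits. Let $\mathcal Z\subseteq\{0,1\}^{\mathcal I}$ be the set of patterns for which some \emph{witness} $(\pi,u)$, with $\pi$ in the class, satisfies (\ref{witness}) for all $p\in\mathcal I$. We claim that there is no $\mathcal I_0\subseteq\mathcal I$ of size $k_0=\lceil n\log^2n\rceil$ on which $\mathcal Z$ realizes all patterns.

Suppose there were. For $\epsilon\in\{0,1\}^{\mathcal I_0}$, define
\[
\Phi_\epsilon=\prod_{p\in\mathcal I_0}\big(x_p^{1-\epsilon_p}F+F_p\big).
\]
At a witness for $\epsilon$, each factor of $\Phi_\epsilon$ is congruent to $(x_p^{1-\epsilon_p}-x_p^{\epsilon_p})F(u)\not\equiv0$. Every other $\Phi_{\epsilon'}$ has a factor congruent to $0$. Hence the $2^{2^{k_0}}$ subset sums of the $\Phi_\epsilon$ are distinct polynomials. But each has at most $(k_0n+1)^n$ coefficients, all Gaussian integers of modulus $e^{O(k_0n^2)}$. This forces $2^{k_0}\le e^{O(n\log n)}$, a contradiction.

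By the Sauer--Shelah lemma, the claim implies $|\mathcal Z|\le(n^2+1)^{k_0}=e^{O(n\log^3n)}$. The bits therefore fall in $\mathcal Z$ with probability at most $2^{-\rho m/2}e^{O(n\log^3n)}=e^{-\Omega(n^2)}$. Summing over the classes, the choices of $(i_0,J_1,J_2)$ and the modes completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:height}]
Work on the events of Proposition \ref{prop:core} and Lemma \ref{lem:rank}, and let $r=\lfloor2n/3\rfloor+1$. Fix a prime $\pi$ with valuation $v$. Some row $u$ of $g_1$, say row $i$, is nonzero modulo $\pi$.

Subtract the first row of $A(u)$ from the others and delete it. The result is $\delta$ times the matrix obtained in the same way from $A'(u)$. The latter has rank at least $3n/4-1\ge r$ modulo $\pi$. By the Cauchy--Binet formula, some $r\times r$ minor of $A(u)$ has valuation at most $rv(\delta)$.

On the other hand, $A(u)=\lambda g_2^{-1}B_{i\cdot\cdot}g_3^{-\top}$. By Jacobi's complementary minor formula, every minor of $g_a^{-1}$ becomes integral when multiplied by $\det g_a$. So every $r\times r$ minor of $A(u)$ has valuation at least $rv(\lambda)-v(\det g_2\det g_3)$. As $\pi$ was arbitrary, $(\delta/\lambda)^r\det g_2\det g_3$ is a nonzero Gaussian integer. Multiplying the resulting inequalities for the three modes gives
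\begin{align}\label{padic}
|\lambda|^{3r}\le|\delta|^{3r}\prod_a|\det g_a|^2 .
\end{align}

Next, $gA=\sigma n\,g\gamma^{-1}C$. By (A2), $\sigma^2\ge\rho/2$, so $\sigma n^{3/2}\ge8$. The definition of $f$ and Lemma \ref{lem:convex} then give
\begin{align}\label{arch}
0\le f(g\gamma^{-1})\le2\log\frac{|\lambda|\,\|B\|_F}{\prod_a|\det g_a|^{1/n}} .
\end{align}
Combining (\ref{padic}) and (\ref{arch}) yields $|\lambda|^{3r-2n}\le|\delta|^{3r}\|B\|_F^{2n}$. Here $3r-2n\ge1$, and $\delta$ divides a nonzero difference of entries of $A$. Thus $\log|\lambda|\le O(n(L+\log n))$.

Since $|\det g_a|\ge1$, (\ref{arch}) bounds both $f(g\gamma^{-1})$ and $\log|\det g_a|^{1/n}$ by $O(n(L+\log n))$. By Lemma \ref{lem:convex}, $t=t(g\gamma^{-1})\le1+20nf(g\gamma^{-1})$. The claim follows from $\cond(g_a)\le4e^t$ and $\|g_a\|_2\le\cond(g_a)|\det g_a|^{1/n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
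Clear denominators, and let $L$ bound the bit lengths of the entries. Run Steps 1--5 with $b$ equal to a large absolute constant times $n^2(L+\log n)$, stopping if the time bound of Theorem \ref{thm1} is exceeded. Divide each $\hat g_a$ by an entry of largest modulus. Using continued fractions, round the real and imaginary parts of all entries to the nearest rationals with denominators at most $2^{b/4}$.

Check exactly whether the resulting triple is invertible and carries $A$ to a nonzero multiple of $B$. If so, rescale it and return it. Otherwise, or if any step fails, report that the tensors are not isomorphic.

This procedure runs in polynomial time and never returns a false isomorphism. Now suppose $A$ lies in the events of Theorem \ref{thm1} and Proposition \ref{prop:height}, and $B=gA$. Every automorphism of $\C$ fixing $\Qi$ maps $g$ to another isomorphism. By Theorem \ref{thm1}(I), it changes each $g_a$ only by a scalar. So the ratios of entries of $g_a$ are fixed by all such automorphisms, and they lie in $\Qi$.

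Each $g_a$ is therefore a multiple of a matrix as in Proposition \ref{prop:height}. Consequently $\cond(g_a)\le2^b$, and the real and imaginary parts of the ratios have denominators at most $2^{b/4}$. Theorem \ref{thm1}(II) gives these ratios to within $O(n2^{-b})$. Distinct rationals with such denominators differ by at least $2^{-b/2}$, so rounding recovers the ratios exactly.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
(I) For rational inputs, the preceding argument applies to all automorphisms of $\C$. So an isomorphism over $\C$ can be rescaled to be rational.

(II) If $A$ and $B$ are isomorphic over $\C$, scale each $g_a$ to an integer matrix with coprime entries, and write $gA=\lambda B$. These matrices are unique up to sign. Hence an integral isomorphism exists exactly when $\lambda=\pm1$ and every $\det g_a=\pm1$.

(III) By Lemma \ref{lem:convex}, the $SL_n(\C)^3$-orbit of $A$ is closed. By Theorem \ref{thm1}(I), its stabilizer is finite, so its dimension is the largest possible. It therefore cannot lie in the boundary of another orbit, and the two closures intersect exactly when $B$ is in the orbit of $A$. Given the isomorphism $gA=B$, which is unique up to scalars with product one, this happens exactly when $\prod_a\det g_a=1$.
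\end{proof}

\end{document}
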